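\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\uF}{\underline{\mathbb F}_2}
\newcommand{\uA}{\underline A}
\newcommand{\uN}{\underline N}
\newcommand{\uT}{\underline T}
\newcommand{\U}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Bord}{\mathfrak N}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\GL}{\mathrm{GL}}
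\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[Thom's theorems for finite group actions]{Thom's theorems for finite group actions in $RO(\Pi B)$-graded ordinary cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every finite group $G$, a closed smooth $G$-manifold is an equivariant boundary if and only if its Stiefel--Whitney numbers vanish, the numbers being taken in the $RO(\Pi B)$-graded ordinary cohomology of Costenoble and Waner. We also prove that every class in Bredon homology with constant $\Z/2$ coefficients is represented by a closed smooth $G$-manifold. Both results come from a splitting of the bottom Postnikov section off the geometric bordism spectrum. The corresponding statement about Chern numbers and unitary bordism is false.
\end{abstract}

\maketitle
\tableofcontents

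\section*{Introduction}

Equivariant ordinary cohomology has Thom classes for all vector bundles, and fundamental classes for all closed manifolds, once its grading is enlarged from $RO(G)$ to the group $RO(\Pi B)$ of Costenoble and Waner \cite{CW}; see \cite{Guide} for an introduction. Costenoble calculated the cohomology of $B_{C_2}U(1)$ in this grading \cite{Co}, with the aim of building a theory of equivariant characteristic classes. Costenoble and Hudson \cite{CH} went on to $B_{C_2}U(2)$ and introduced characteristic numbers of complex curves and surfaces. Beaudry, Lewis, May, Pauli, and Tatum \cite{BO1} treated $B_{C_2}O(1)$. These calculations raise the question of how much geometry the new classes can see.

Nonequivariantly, the answer begins with two theorems of Thom \cite{Thom}: Stiefel--Whitney numbers determine unoriented bordism, and every mod~2 homology class is represented by a manifold. To our knowledge, equivariant versions have been available only for special groups. For groups of odd order, bordism reduces to nonequivariant invariants of the fixed sets and their normal bundles; see \cite{CF,Stong}. Characteristic numbers in Borel cohomology are complete invariants for elementary abelian 2-groups \cite{tD}, but not for finite groups in general \cite{BtD}. Thom's method also appears to break down. It rests on the splitting of $MO$ as a wedge of Eilenberg--Mac\,Lane spectra, and Costenoble \cite{Co89} found nonzero $k$-invariants in the bordism spectrum already for $G=C_2$.

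In this paper we prove both of Thom's theorems for every finite group $G$ and every $G$-CW complex $X$.
\begin{enumerate}
\item A closed smooth $G$-manifold over $X$ bounds over $X$ if and only if its Stiefel--Whitney numbers in $RO(\Pi B)$-graded ordinary cohomology vanish (Theorem~\ref{thm:numbers}). One explicit coefficient Mackey functor suffices.
\item Every class in $H_n^G(X_+;\uF)$ is the image of the fundamental cycle of a closed smooth $G$-manifold (Theorem~\ref{thm:realization}).
\end{enumerate}
We also characterize the systems of numbers that come from manifolds (Theorem~\ref{thm:relations}), generalizing Dold's theorem that the Wu relations are complete \cite{Dold}. All three results follow from Theorem~\ref{thm:splitting}, which says that the map from the geometric bordism spectrum $mO$ to its zeroth Postnikov section has a right inverse.

The proof does not calculate the cohomology of $B_GO(n)$, or even that of a point. It depends on one class of line bundles. Among the generators found in \cite{Co} is a class $\zeta_1$ in grading $\omega-2$, where $\omega$ is the tautological bundle; nonequivariantly it is just the unit. Its real counterpart lies in grading $\omega-1$ over $B_GO(1)$, and bordism has such a class for a tautological reason. We show in Theorem~\ref{thm:criterion} that the unit of \emph{any} ring $G$-spectrum with such a class factors through an Eilenberg--Mac\,Lane spectrum.

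Part~\ref{part:background} introduces the coefficients, the bordism spectrum, and the characteristic numbers. Part~\ref{part:splitting} constructs the splitting, first for 2-groups and then in general, and deduces the results above. Part~\ref{part:limits} shows that two natural strengthenings fail: $mO$ need not be a wedge of $RO(G)$-graded suspensions of its zeroth Postnikov section, and Chern numbers do not determine unitary bordism.

The method owes much to Mitchell and Priddy \cite{MP}, who filtered $H\mathbb F_p$ with Steinberg summands as layers, and to Sankar \cite{Sankar}, who extended this to $p$-groups and showed that the filtration splits after smashing with $H\underline{\mathbb F}_p$. Proposition~\ref{prop:layers} is essentially Sankar's description of the layers at the prime 2. We derive the form we need from a theorem of Arone, Dwyer, and Lesh \cite{ADL}. The use of products to control the higher layers also comes from \cite{MP,Sankar}. Our contribution is to apply this mechanism to bordism, by mapping the second stage of the filtration to $mO$, and to carry the result to all finite groups. For the last step we use the decomposition of 2-local $G$-spectra that goes back to Dress and Araki \cite{Araki}.

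\part{Equivariant ordinary cohomology and bordism}\label{part:background}

\section{The coefficients}

Throughout, $G$ is a finite group, $G$-spectra are genuine, $S$ is the sphere spectrum, and $[X,Y]^G$ is the group of stable $G$-maps. Homology and cohomology are reduced. An orthogonal spectrum $X$ determines, for each $G$, the $G$-spectrum
\[
 \hocolim_{V\subset\U}\Sigma^{-V}\Sigma^\infty X(V),
\]
where $V$ runs through the finite-dimensional subrepresentations of a complete universe $\U$. We call this $G$-spectrum $X$ again.

By a \emph{ring $G$-spectrum} we mean a $G$-spectrum $E$ with maps $\eta\colon S\to E$ and $\mu\colon E\wedge E\to E$ such that $\eta$ is a two-sided unit up to homotopy. A map between spectra under $S$ is \emph{unital} if it commutes with the maps from $S$ up to homotopy.

Let $\uA$ be the Burnside ring Mackey functor and $\uF$ the constant Mackey functor, whose restrictions are identities. The \emph{marks} of a virtual $K$-set $Z$ are the integers $|Z^J|$ for $J\leq K$.

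\begin{definition}
Let $\uN$ be the quotient of $\uA$ given by
\[
 \uN(G/K)=A(K)\big/\{Z\mid\text{all marks of $Z$ are even}\}.
\]
\end{definition}

This is a Mackey functor because each mark of a restricted or induced set is a sum of marks of the original set. If $G$ is a 2-group, all marks of $Z$ are congruent to $|Z|$ modulo 2, so $\uN=\uF$.

\begin{lemma}\label{lem:dual}
There is a Mackey functor $\uN^*$ with $\uN^*(G/K)=\Hom(\uN(G/K),\F)$ and a natural isomorphism
\[
 [Y,H\uN^*]^G\cong\Hom\bigl(\pi_0^G(H\uN\wedge Y),\F\bigr).
\]
If $y\in\pi_n^G(Y)$ has nonzero Hurewicz image in $\pi_n^G(H\uN\wedge Y)$, then there is a map $w\colon Y\to\Sigma^nH\uN^*$ with $w\circ y\neq0$.
\end{lemma}

\begin{proof}
The groups $\pi_*^G(H\uN\wedge Y)$ are $\F$-vector spaces, so the right side is a cohomology theory in $Y$. By the Wirthm\"uller isomorphism, its representing spectrum has homotopy groups $\pi_j^K=\Hom(\pi_{-j}^KH\uN,\F)$. These vanish for $j\neq0$, which proves the first statement. For the second, take $w$ to correspond to a functional that is nonzero on the Hurewicz image of $y$. By naturality, $w\circ y$ is a functional on $\uN(G/G)$ that is nonzero on $1$.
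\end{proof}

\section{The bordism spectrum}

We recall the spectrum $mO$ from \cite[\S6.1]{Schwede}.

\begin{definition}
Let $D_m(V)$ be the one-point compactification of the space of affine $m$-planes in $V\oplus\R^m$. Translation of planes defines maps $S^W\wedge D_m(V)\to D_m(W\oplus V)$, making $D_m$ an orthogonal spectrum. Sending a plane $P$ to $P\times\R$ gives inclusions
\[
 S=D_0\subset D_1\subset D_2\subset\cdots,
\]
and $mO$ is their union.
\end{definition}

Products of planes make $mO$ a ring $G$-spectrum. An affine plane is specified by a linear plane and a vector orthogonal to it, so $D_m(V)$ is the Thom space of $\omega^\perp$ over the Grassmannian of $m$-planes in $V\oplus\R^m$, where $\omega$ is the tautological bundle. As a $G$-spectrum, therefore,
\begin{equation}\label{eq:thom}
 D_m\simeq B_GO(m)^{\R^m-\omega}.
\end{equation}

Let $X$ be a $G$-CW complex. Write $\Bord_n^G(X)$ for the bordism group of pairs $(M,f)$, where $M$ is a closed smooth $n$-dimensional $G$-manifold and $f\colon M\to X$ is a $G$-map. There is no restriction on isotropy. For $m\geq n$, the Pontryagin--Thom collapse, the classifying map of $TM\oplus\R^{m-n}$, and $f$ define a map
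\[
 c_m(M,f)\colon S^n\to M^{\R^n-TM}\to D_m\wedge X_+.
\]
These maps are compatible as $m$ increases, and with restriction to subgroups.

\begin{theorem}[{Wasserman \cite{Wasserman}; see \cite[Theorem~6.2.33]{Schwede}}]\label{thm:PT}
For every integer $n$, this construction is a natural isomorphism
$\Bord_n^G(X)\cong\pi_n^G(mO\wedge X_+)$. \qed
\end{theorem}

In particular, $mO$ is connective, and $\pi_0^K(mO)$ is the quotient of $A(K)$ by the relation of bordism.

\section{Stiefel--Whitney numbers}

A $G$-vector bundle $\xi$ over $B$ determines a grading $\xi\in RO(\Pi B)$. The Thom isomorphism of \cite[\S3.11]{CW} gives
\[
 H_G^{\xi+\alpha}(B_+;\uT)\cong[B^{-\xi},\Sigma^\alpha H\uT]^G
\]
for $\alpha\in RO(G)$ and any Mackey functor $\uT$. We use no other gradings, so the reader may take this as a definition. When $B=M$ is a closed manifold and $\xi=TM$, evaluation on the fundamental class is composition with the collapse $S\to M^{-TM}$. By \eqref{eq:thom},
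\[
 H_G^{\omega-1}\bigl((B_GO(n+1)\times X)_+;\uT\bigr)\cong[D_{n+1}\wedge X_+,\Sigma^nH\uT]^G.
\]

\begin{definition}\label{def:numbers}
Let $w$ be an element of this group and let $(M,f)$ have dimension $n$. Pull $w$ back along $f$ and the classifying map of $TM\oplus\R$ to get a class in $H_G^{TM}(M_+;\uT)$. Its value on the fundamental class,
\[
 w[M,f]=w\circ c_{n+1}(M,f)\in\uT(G/G),
\]
is a \emph{Stiefel--Whitney number} of $(M,f)$ with coefficients in $\uT$.
\end{definition}

For the trivial group and $\F$ coefficients these are the usual numbers. The grading $TM$ generally lies outside $RO(G)$, which is why the larger grading is needed. We add a trivial line to $TM$ in order to exclude unstable invariants such as the integral Euler characteristic.

\begin{lemma}\label{lem:invariance}
If $(M,f)$ bounds, all of its Stiefel--Whitney numbers vanish.
\end{lemma}

\begin{proof}
Let $M=\partial W$, with $f$ extended over $W$. Since $TW|M=TM\oplus\R$, the map $c_{n+1}(M,f)$ factors through the $n$th suspension of
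\[
 S\to M^{-TM}\to\Sigma W^{-TW}.
\]
By Atiyah duality this composite is dual to $\Sigma^{-1}(W/M)\to M_+\to S$, which is null because $M_+\to S$ extends over $W_+$.
\end{proof}

\part{The splitting of $mO$}\label{part:splitting}

\section{The filtration of $H\uF$}

Let $\F[S^V]$ be the topological $\F$-vector space generated by $S^V$, with the base point set equal to zero. Its points are the finite subsets of $V$. Two elements of a subset cancel when they collide, and an element disappears when it goes to infinity. By the equivariant Dold--Thom theorem \cite{dS}, the orthogonal spectrum $V\mapsto\F[S^V]$ is a model for $H\uF$.

\begin{definition}
Let $F_n(V)\subset\F[S^V]$ consist of the subsets with at most $n$ elements; it is a quotient of $(S^V)^n$. These spaces form a filtration
\[
 S=F_1\subset F_2\subset\cdots\subset H\uF
\]
by levelwise $G$-cofibrations. For $n\geq2$, let $L_n=F_n/F_{n-1}$.
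\end{definition}

Cartesian product of subsets gives pairings $F_a\wedge F_b\to F_{ab}$, which pass to pairings $L_a\wedge L_b\to L_{ab}$.

The link with bordism is a version of the classical identification of pairs of points on a sphere with its chords. We arrange the formula so that it commutes with the structure maps.

\begin{lemma}\label{lem:chord}
There is a unital map of orthogonal spectra $F_2\to D_1$.
\end{lemma}

\begin{proof}
Send the empty set to the base point and $\{x\}$ to the vertical line $\{x\}\times\R$. Given $x\neq y$ in $V$, let $u$ be a unit vector parallel to $x-y$, and write $x=z+au$ and $y=z+bu$ with $z\perp u$. Send $\{x,y\}$ to the line
\[
 \bigl\{\bigl(z+tu,\ (a+b)t-\beta\bigr)\mid t\in\R\bigr\}\subset V\oplus\R,
 \qquad \beta=ab+|a-b|^{-1}.
\]
This line does not depend on the sign of $u$ or on the order of $x$ and $y$. The construction commutes with isometries and with translation by vectors orthogonal to $V$. It remains to check continuity on $S^V\times S^V$, as $(x,y)$ approaches a degenerate pair. The squared distance from the line to the origin is
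\[
 |z|^2+\frac{\beta^2}{1+(a+b)^2}.
\]

If $x$ and $y$ tend to the same point of $V$, then $a$ and $b$ are bounded and $\beta\to\infty$, so the line tends to the base point.

If $x\to x_0\in V$ and $y\to\infty$, then $z$ and $a$ are bounded and $|b|\to\infty$. The slope $a+b$ tends to infinity in absolute value, and the line meets $V$ at $t=\beta/(a+b)=a+o(1)$. Thus it tends to $\{x_0\}\times\R$.

If both points tend to infinity, we may pass to a subsequence on which either $|z|\to\infty$ or both $|a|$ and $|b|$ tend to infinity. In the latter case $|\beta|\geq|ab|-1$ eventually, and $|ab|/(1+|a|+|b|)\to\infty$. In both cases the line tends to the base point.
\end{proof}

\section{The layers of the filtration}

Fix $n\geq2$. A \emph{graph subgroup} of $G\times\Sigma_n$ is the graph of a homomorphism from a subgroup of $G$ to $\Sigma_n$. Let $E_G\Sigma_n$ be the $(G\times\Sigma_n)$-CW complex whose fixed sets are contractible for graph subgroups and empty for all others. For a based $\Sigma_n$-space $Z$, define the $G$-spectrum
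\[
 \cB(Z)=\Sigma^\infty\bigl((E_G\Sigma_n)_+\wedge_{\Sigma_n}Z\bigr).
\]

We use the same symbol for a poset and its nerve, and write $Z^\diamond$ for the cofiber of $Z_+\to S^0$. Let $\cP_n$ be the poset of partitions of an $n$-element set, omitting the discrete partition and the partition with one block.

When $n=2^k$, take the $n$-element set to be the group $\Delta=\{\pm1\}^k$, and regard $\Delta$ as a subgroup of $\Sigma_n$ by translation. Its normalizer is $\Aff=\Delta\rtimes\GL$, where $\GL=\GL_k(\F)$. The partitions into cosets of proper nontrivial subgroups form the Tits building $\cT\subset\cP_n$, on which $\Delta$ acts trivially. The coordinate subgroups form an apartment $\cC\subset\cT$, with $\cC^\diamond\cong S^{k-1}$.

\begin{lemma}\label{lem:partition}
There is an equivalence $L_n\simeq S^1\wedge\cB(\cP_n^\diamond)$. If $n=2^k$, the product $L_2^{\wedge k}\to L_n$ is equivalent to the result of applying $S^1\wedge\cB(-)$ to
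\[
 (\Sigma_n)_+\wedge_\Delta\cC^\diamond\to\cP_n^\diamond.
\]
\end{lemma}

\begin{proof}
The space $L_n(V)$ is the one-point compactification of the space of $n$-element subsets of $V$. Splitting off the center of mass gives
\[
 L_n(V)=S^V\wedge Y_n(V)/\Sigma_n,
\]
where $Y_n(V)$ is the compactified space of $n$-tuples of distinct points with sum zero. Hence $L_n\simeq\Sigma^\infty Y_n/\Sigma_n$, where $Y_n$ is the union of the $Y_n(V)$ over any complete universe $\U$.

Let $W\subset\U^n$ be the space of tuples with sum zero, and let $W_\pi\subset W$ consist of those constant on the blocks of $\pi$. Put $Z=\bigcup_{\pi\in\cP_n}S(W_\pi)$, where $S(-)$ denotes the unit sphere. In polar coordinates, $Y_n=S^1\wedge(S(W)_+/Z_+)$. Consider the maps
\begin{equation}\label{eq:zigzag}
 Z\longleftarrow\hocolim_{\pi\in\cP_n}S(W_\pi)\longrightarrow\cP_n,
 \qquad S(W)\longrightarrow *.
\end{equation}

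We claim that these are equivalences on the fixed points of each graph subgroup $\Gamma$. Let $\pi$ be a $\Gamma$-invariant partition with at least two blocks. Then $W_\pi$ is the tensor product of $\U$ with a nonzero representation of $\Gamma$. Since $\U$ is complete, $W_\pi^\Gamma$ is infinite-dimensional, and $S(W_\pi)^\Gamma$ is contractible. This proves the claim for the two maps pointing right. Next, the partition recording which entries of a $\Gamma$-fixed tuple coincide is $\Gamma$-invariant. Thus $Z^\Gamma$ is the union of the spheres $S(W_\pi)^\Gamma$ for $\pi\in\cP_n^\Gamma$. These spheres intersect according to $W_\pi\cap W_{\pi'}=W_{\pi\vee\pi'}$, so their union is also their homotopy colimit. This proves the claim.

The group $\Sigma_n$ acts freely on $Y_n$ away from the base point. We therefore have $(G\times\Sigma_n)$-equivalences
\[
 Y_n\simeq(E_G\Sigma_n)_+\wedge Y_n\simeq S^1\wedge(E_G\Sigma_n)_+\wedge\cP_n^\diamond,
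\]
and passing to orbits gives the first statement.

Now let $n=2^k$, and form $W$ from the complete universe $\U^k$. Let $W'=\U^k$, with $\Delta$ acting by signs. The product is induced by the linear $(G\times\Delta)$-embedding
\[
 W'\to W,\qquad(v_1,\dots,v_k)\mapsto(\epsilon_1v_1,\dots,\epsilon_kv_k)_{\epsilon\in\Delta}.
\]
For a proper nonempty set $I\subset\{1,\dots,k\}$, let $W'_I$ be the subspace where $v_i=0$ for all $i\in I$. Then $Y_2^{\wedge k}=S^1\wedge(S(W')_+/Z'_+)$, where $Z'=\bigcup_IS(W'_I)$. The argument above applies to this arrangement, with $\cC$ in place of $\cP_n$ and $\Delta$ in place of $\Sigma_n$. The embedding carries $W'_I$ into $W_\pi$, where $\pi$ is the partition into cosets of $\{\pm1\}^I$. It therefore induces a map between the two versions of \eqref{eq:zigzag} that covers the inclusion $\cC\to\cP_n$. The second statement follows on passing to orbits.
\end{proof}

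We need the following special case of the main theorem of \cite{ADL}. A Mackey functor $\uT$ for $\Sigma_n$ is \emph{projective relative to 2-subgroups} if the transfer $\uT(\Sigma_n/P\times-)\to\uT$ is a split epimorphism of Mackey functors, where $P$ is a Sylow 2-subgroup.

\begin{theorem}[{\cite[Theorem~1.1]{ADL}}]\label{thm:ADL}
Let $\uT$ be a Mackey functor for $\Sigma_n$ with values in $\Z_{(2)}$-modules. Assume that $\uT$ is projective relative to 2-subgroups, and that the centralizer of each subgroup $Q$ acts trivially on $\uT(\Sigma_n/Q)$. If $n$ is not a power of $2$, then the Bredon homology $H_*^{\Sigma_n}(\cP_n^\diamond;\uT)$ vanishes. If $n=2^k$, then
\begin{equation}\label{eq:ADL}
 (\Sigma_n)_+\wedge_{\Aff}(E\GL_+\wedge\cT^\diamond)\to\cP_n^\diamond
\end{equation}
induces an isomorphism on $H_*^{\Sigma_n}(-;\uT)$. \qed
\end{theorem}

\begin{proposition}\label{prop:layers}
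Let $G$ be a 2-group, and localize at $2$. If $n$ is not a power of $2$, then $L_n\simeq*$. If $n=2^k$, then the product $L_2^{\wedge k}\to L_n$ has a right inverse.
\end{proposition}

\begin{proof}
Fix $K\leq G$. The Adams isomorphism \cite[II.7]{LMS} gives
\[
 \pi_j^K\cB(Z)\cong\pi_j^{K\times\Sigma_n}\bigl(\Sigma^\infty(E_G\Sigma_n)_+\wedge Z\bigr).
\]
Thus the coefficient systems $\uT_j(\Sigma_n/Q)=\pi_j^K\cB(\Sigma_n/Q_+)_{(2)}$ are Mackey functors for $\Sigma_n$. We check the hypotheses of Theorem~\ref{thm:ADL}.

The composite $\uT_j\to\uT_j(\Sigma_n/P\times-)\to\uT_j$ of restriction and transfer is induced by the action of the Burnside ring element $[\Sigma_n/P]$ on $\Sigma^\infty(E_G\Sigma_n)_+$. The geometric fixed points of this spectrum vanish except at graph subgroups $\Gamma$. There the element acts as $|(\Sigma_n/P)^\Gamma|$, which is odd because $\Gamma$ is a 2-group. The composite is therefore an isomorphism, and $\uT_j$ is projective relative to 2-subgroups.

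An element centralizing $Q$ acts on $E_G\Sigma_n$ by a $(G\times Q)$-map. By the universal property this map is $(G\times Q)$-homotopic to the identity. Hence the element acts trivially on $\uT_j(\Sigma_n/Q)$.

Theorem~\ref{thm:ADL} and the equivariant Atiyah--Hirzebruch spectral sequence now apply for every $K$. They show that $\cB(\cP_n^\diamond)\simeq*$ unless $n=2^k$. They also show that, for $n=2^k$, the map \eqref{eq:ADL} induces an equivalence
\[
 \bigl(\Sigma^\infty(E_G\Sigma_n/\Delta)_+\wedge\cT^\diamond\bigr)_{h\GL}\simeq\cB(\cP_n^\diamond).
\]
By Lemma~\ref{lem:partition}, it remains to find a right inverse of
\[
 a\colon\Sigma^\infty\GL_+\wedge\cC^\diamond\to\Sigma^\infty\cT^\diamond
\]
in the category of 2-local spectra with $\GL$-action, that is, of modules over $S_{(2)}[\GL]$. Smashing that inverse with $(E_G\Sigma_n/\Delta)_+$ and taking homotopy orbits will finish the proof.

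By the Solomon--Tits theorem, the homology of $\cT^\diamond$ is the Steinberg module, concentrated in degree $k-1$ and generated by the class of the apartment. The Steinberg module is projective over $\Z_{(2)}[\GL]$. So there is an idempotent $e\in\Z_{(2)}[\GL]$ such that $a_*$ maps $\Z_{(2)}[\GL]e$ isomorphically onto it. Since $\pi_0S_{(2)}[\GL]=\Z_{(2)}[\GL]$, this idempotent splits a summand off the source of $a$. The restriction of $a$ to that summand is a homology isomorphism of bounded below spectra, hence an equivalence.
\end{proof}

\section{The splitting for 2-groups}

\begin{definition}
A \emph{$\zeta$-class} for a ring $G$-spectrum $E$ is a unital map $D_1\to E$.
\end{definition}

By \eqref{eq:thom}, this is a class in grading $\omega-1$ over $B_GO(1)$ that restricts to $1$ at the trivial line. It is the real analogue of the generator $\zeta_1$ of \cite{Co}, and a universal form of what are called inverse Thom classes in \cite{Schwede}. The inclusion $D_1\subset mO$ is a $\zeta$-class.

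The unit $S^1\to D_1(\R)\cong\R P^2$ has order two. So, if $E$ has a $\zeta$-class, then $2\eta=0$, the identity map of $E$ is killed by $2$, and $E$ is 2-local.

\begin{proposition}\label{prop:twogroups}
Let $G$ be a 2-group and let $E$ be a ring $G$-spectrum with a $\zeta$-class. Then there is a unital map $H\uF\to E$.
\end{proposition}

\begin{proof}
We may localize all spectra at 2. Consider the cofibration sequences
\[
 F_{n-1}\to F_n\xrightarrow{q_n}L_n\xrightarrow{\delta_n}\Sigma F_{n-1}.
\]
We first show that, for every $n\geq2$,
\begin{equation}\label{eq:null}
 \eta\wedge\delta_n\colon L_n\to E\wedge\Sigma F_{n-1}\quad\text{is null.}
\end{equation}
This is equivalent to the existence of a map $\sigma_n\colon L_n\to E\wedge F_n$ with $(1\wedge q_n)\sigma_n=\eta\wedge1$.

For $n=2$, statement \eqref{eq:null} says that $\eta$ extends over $F_2$, which is true by Lemma~\ref{lem:chord}. If $n$ is not a power of 2, then $L_n\simeq*$ by Proposition~\ref{prop:layers}. Let $n=2^k$, and let $m\colon L_2^{\wedge k}\to L_n$ be the product. Using the multiplications of $E$ and of the filtration, form
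\[
 L_2^{\wedge k}\xrightarrow{\sigma_2^{\wedge k}}(E\wedge F_2)^{\wedge k}\cong E^{\wedge k}\wedge F_2^{\wedge k}\to E\wedge F_n.
\]
The composite of this map with $1\wedge q_n$ is $\eta\wedge m$. Precomposing with the right inverse of $m$ given by Proposition~\ref{prop:layers} produces $\sigma_n$. This proves \eqref{eq:null}.

Starting from $s_1=\eta$, suppose that we have constructed $s_{n-1}\colon F_{n-1}\to E$. The obstruction to extending it over $F_n$ is
\[
 \Sigma s_{n-1}\circ\delta_n=\Sigma\mu\circ(1\wedge\Sigma s_{n-1})\circ(\eta\wedge\delta_n)=0.
\]
We obtain a compatible sequence of maps $s_n$. By the Milnor exact sequence it comes from a map out of $\hocolim F_n=H\uF$.
\end{proof}

\section{The splitting for all finite groups}

Call a finite group \emph{2-perfect} if it has no nontrivial quotient that is a 2-group. Every finite group $K$ has exactly one normal 2-perfect subgroup whose quotient is a 2-group, denoted $O^2(K)$.

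For $L\leq G$, write $NL$ for its normalizer and $WL=NL/L$. The geometric fixed point functor $\Phi^L$, from $G$-spectra to $WL$-spectra, has the right adjoint
\[
 R_LY=G_+\wedge_{NL}\bigl(\tilde E\mathcal F[L]\wedge Y\bigr).
\]
Here $\mathcal F[L]$ is the family of subgroups of $NL$ not containing $L$, and $Y$ is inflated to $NL$; see \cite[II.6, II.9]{LMS}. By adjunction,
\begin{equation}\label{eq:RL}
 \pi_j^K(R_LY)=[\Sigma^j(G/K)^L_+,Y]^{WL}.
\end{equation}

Let $W$ be a finite group with Sylow 2-subgroup $P$. For a 2-local $W$-spectrum $Y$, let $\ell Y$ be the telescope that inverts the action of $[W/P]\in A(W)$. The mark $|(W/P)^J|$ is odd when $J$ is a 2-group and is zero otherwise. Thus $\Phi^JY\to\Phi^J\ell Y$ is an equivalence for 2-groups $J$, and $\Phi^J\ell Y\simeq*$ for all other $J$.

In the next two lemmas, products run over representatives $L$ of the conjugacy classes of 2-perfect subgroups of $G$. The first is a form of the decomposition in \cite{Araki}.

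\begin{lemma}\label{lem:araki}
For every 2-local $G$-spectrum $E$, the natural map
\[
 E\to\prod_LR_L(\ell\Phi^LE)
\]
is an equivalence.
\end{lemma}

\begin{proof}
We check this on geometric $K$-fixed points. The spectrum $\Phi^KR_LY$ is the wedge of the spectra $\Phi^{g^{-1}Kg/L}Y$, over the cosets $gNL$ such that $L\leq g^{-1}Kg\leq NL$. For $Y=\ell\Phi^LE$, such a summand vanishes unless $g^{-1}Kg/L$ is a 2-group, which means that $gLg^{-1}=O^2(K)$. Exactly one pair $(L,gNL)$ satisfies this condition, and after conjugating $K$ we may take $g=1$. The map in question is then the canonical equivalence $\Phi^KE\simeq\Phi^{K/L}\Phi^LE$.
\end{proof}

\begin{lemma}\label{lem:HN}
There is a unital equivalence $H\uN\simeq\prod_LR_L(H\uF)$.
\end{lemma}

\begin{proof}
By \eqref{eq:RL}, the homotopy of the product is concentrated in degree zero, and $\pi_0^KR_L(H\uF)$ is the group of $WL$-invariant functions $(G/K)^L\to\F$. The 2-localized unit map factors as
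\[
 S_{(2)}\simeq\prod_LR_L(\ell S_{(2)})\to\prod_LR_L(H\uF),
\]
using $\ell H\uF\simeq H\uF$. By \eqref{eq:RL} again, this map is onto on each $\pi_0^K$. It sends a $K$-set $Z$ to the functions $gK\mapsto|Z^{g^{-1}Lg}|\bmod2$. Its kernel in $A(K)$ therefore consists of the virtual sets with even marks at all 2-perfect subgroups. Since $|Z^J|\equiv|Z^{O^2(J)}|\pmod 2$, these are the virtual sets all of whose marks are even.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $G$ be any finite group and let $E$ be a ring $G$-spectrum with a $\zeta$-class. Then there is a unital map $H\uN\to E$.
\end{theorem}

\begin{proof}
Fix a 2-perfect subgroup $L$, and put $W=WL$. The inclusions $D_1(V^L)\to D_1(V)^L$, for representations $V$ of $NL$, define a unital map of $W$-spectra $D_1\to\Phi^LD_1$. Hence the ring $W$-spectrum $\Phi^LE$ has a $\zeta$-class.

Let $P$ be a Sylow 2-subgroup of $W$. Proposition~\ref{prop:twogroups} gives a unital $P$-map $H\uF\to\Phi^LE$. Its transfer is a $W$-map $H\uF\to\Phi^LE$ whose restriction to $S$ is $[W/P]\eta$. Map on to $\ell\Phi^LE$ and compose with the inverse of $[W/P]$. The result is a unital $W$-map $s_L\colon H\uF\to\ell\Phi^LE$. By the two lemmas,
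\[
 H\uN\simeq\prod_LR_L(H\uF)\xrightarrow{\ \prod R_L(s_L)\ }\prod_LR_L(\ell\Phi^LE)\simeq E
\]
is the required unital map.
\end{proof}

\section{Thom's theorems}

We now take $E=mO$. In this section $G$ is any finite group and $X$ is any $G$-CW complex.

\begin{theorem}\label{thm:splitting}
The unit induces an isomorphism $\uN\cong\underline\pi_0(mO)$, and the Postnikov map $mO\to H\uN$ has a right inverse. The Hurewicz map
\[
 h\colon mO\to H\uN\wedge mO
\]
has a left inverse.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:criterion} gives a unital map $s\colon H\uN\to mO$. It is onto on $\underline\pi_0$, because the unit of $mO$ is. If a finite $K$-set $Z$ bounds a compact one-dimensional $K$-manifold $W$, then $Z^J$ is the boundary of the union of the one-dimensional components of $W^J$. So all marks of $Z$ are even, and $s$ is also injective on $\underline\pi_0$. This proves the first sentence.

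Let $r=\mu\circ(s\wedge1)\colon H\uN\wedge mO\to mO$. Since $s$ is unital, $rh=\mu\circ(\eta\wedge1)=1$.
\end{proof}

In particular $H\uN$ has a $\zeta$-class, so the converse of Theorem~\ref{thm:criterion} also holds.

\begin{theorem}\label{thm:numbers}
Let $M$ be a closed smooth $n$-dimensional $G$-manifold and let $f\colon M\to X$ be a $G$-map. The following are equivalent.
\begin{enumerate}
\item $M$ is the boundary of a compact smooth $G$-manifold over which $f$ extends equivariantly.
\item All Stiefel--Whitney numbers of $(M,f)$, with all coefficients, vanish.
\item All Stiefel--Whitney numbers of $(M,f)$ with coefficients in $\uN^*$ vanish.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma~\ref{lem:invariance} shows that (1) implies (2), and (3) is a special case of (2). Assume (3). By Lemma~\ref{lem:dual}, the Hurewicz image of $c_{n+1}(M,f)$ in $\pi_n^G(H\uN\wedge D_{n+1}\wedge X_+)$ is zero. Let $y\in\pi_n^G(mO\wedge X_+)$ be the image of $c_{n+1}(M,f)$. By naturality $h(y)=0$, so $y=rh(y)=0$. Theorem~\ref{thm:PT} gives (1).
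\end{proof}

When $G$ is a 2-group, $\uN^*(G/G)=\F$, so the numbers in (3) are integers modulo 2, as in Thom's theorem. Here is the equivariant form of a familiar consequence.

\begin{corollary}
Let $M$ be a closed smooth $G$-manifold with $TM\oplus\R^a\cong M\times(V\oplus\R^a)$ for some $a\geq0$ and some representation $V$ with $V^G\neq0$. Then $M$ bounds equivariantly.
\end{corollary}

\begin{proof}
The classifying map of $TM\oplus\R^a$ is constant, so the class of $M$ factors as $S^n\to S^{n-V}\to mO$. The Hurewicz image of the first map lies in $[S^V,H\uN]^G$, which is zero because $S^V$ is the suspension of a $G$-space. Apply Theorems~\ref{thm:splitting} and~\ref{thm:PT}.
\end{proof}

We turn to the representation of homology classes. The group $H_n^G(X_+;\uF)$ is the homology of the complex $C_*(X;\F)^G$ of invariant cellular chains. In an equivariant triangulation of a closed smooth $G$-manifold $M$, the sum of the top simplices is an invariant cycle. Write $\langle M\rangle\in H_n^G(M_+;\uF)$ for its class.

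\begin{theorem}\label{thm:realization}
The homomorphism
\[
 \Bord_n^G(X)\to H_n^G(X_+;\uF),\qquad(M,f)\mapsto f_*\langle M\rangle,
\]
has an additive right inverse that is natural in $X$. In particular, every invariant mod~2 cycle in $X$ is invariantly homologous to the image of a closed smooth $G$-manifold.
\end{theorem}

\begin{proof}
Let $t\colon mO\to H\uN\to H\uF$ be the Postnikov map followed by projection to the factor of Lemma~\ref{lem:HN} with $L$ trivial. Both maps have right inverses, so $t$ has one. It remains to see that $t$ induces the stated homomorphism.

By naturality it suffices to treat the identity map of $M$. There are no chains above dimension $n$, so the restriction $H_n^G(M_+;\uF)\to H_n(M_+;\F)$ is injective. Nonequivariantly, $t$ is the unique unital map $MO\to H\F$, which is the Thom class. It sends the identity map of $M$ to the fundamental class, and this is the restriction of $\langle M\rangle$.
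\end{proof}

By Lemma~\ref{lem:dual}, an element of $\pi_n^G(H\uN\wedge mO\wedge X_+)$ can be viewed as a proposed system of values for the stable characteristic classes. Our last theorem says that such a system comes from a manifold exactly when it is primitive for the stable cooperations. For the trivial group this condition is the set of Wu relations, and the result is Dold's \cite{Dold}.

\begin{theorem}\label{thm:relations}
Write $H=H\uN$ and $Y=mO\wedge X_+$. The following sequence is exact:
\[
 0\to\Bord_n^G(X)\xrightarrow{h}\pi_n^G(H\wedge Y)
 \xrightarrow{\ \eta\wedge1\wedge1\,-\,1\wedge\eta\wedge1\ }\pi_n^G(H\wedge H\wedge Y).
\]
\end{theorem}

\begin{proof}
The composite is zero, and $h$ is injective by Theorem~\ref{thm:splitting}. Suppose that $(\eta\wedge1\wedge1)x=(1\wedge\eta\wedge1)x$. Applying $1\wedge r$ to both sides gives $h(rx)=x$.
\end{proof}

\begin{remark}
The left inverse in Theorem~\ref{thm:splitting} is a map of $G$-spectra. It therefore applies equally to the cohomology theory represented by $mO$, to $RO(G)$ gradings, and to twists by virtual bundles. Theorem~\ref{thm:criterion} also applies to tom Dieck's homotopical bordism spectrum $MO_G$, which receives a unital map from $mO$. Hence the Hurewicz map of $MO_G$ has a left inverse as well.
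\end{remark}

\part{Limits of the results}\label{part:limits}

\section{$mO$ is not a wedge of suspensions of $H\uN$}

Nonequivariantly, a retract of $H\F\wedge Y$ is a wedge of suspensions of $H\F$, so Theorem~\ref{thm:splitting} recovers Thom's splitting of $MO$. One might hope for the same conclusion equivariantly if suspensions by representations are allowed. The following rules this out.

\begin{proposition}
If $G=(\Z/2)^3$, there is no $G$-spectrum $Z$ with $mO\simeq H\uN\wedge Z$.
\end{proposition}

\begin{proof}
The ring $\pi_*\Phi^GmO$ is the bordism ring of fixed-point data, graded by total dimension; see \cite[\S6.2]{Schwede}. It is polynomial over $\Bord_*$ on the bundles $\omega\otimes\lambda$ over $\R P^{i-1}$, where $i\geq1$ and $\lambda$ is one of the seven nontrivial real characters. Its Poincar\'e series is thus
\[
 p(t)=\prod_{i\geq1}(1-t^i)^{-m_i},\qquad m_i\in\{7,8\},
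\]
which converges and has no zeros for $|t|<1$.

Here $\uN=\uF$. Holler and Kriz \cite{HK} showed that $\pi_*\Phi^GH\uF$ has Poincar\'e series
\[
 q(t)=\frac{(1+t)(1+3t)}{(1-t)^3}.
\]
The spectrum $\Phi^GH\uF$ is an $H\F$-module. So an equivalence $mO\simeq H\uF\wedge Z$ would give $p(t)=q(t)z(t)$, where $z(t)$ is the Poincar\'e series of $H_*(\Phi^GZ;\F)$. The coefficients of $z$ are nonnegative and bounded by those of $p$, so $z$ converges for $|t|<1$. It follows that $p(-1/3)=0$, a contradiction.
\end{proof}

\section{Chern numbers do not determine bordism}

We return to complex bundles, the setting of \cite{Co,CH}. A stably complex $G$-manifold has an invariant complex structure on $TM\oplus\R^a$, say of complex rank $m$. As in Definition~\ref{def:numbers}, a class
\[
 w\in H_G^{\omega-a+\alpha}(B_GU(m)_+;\uT),\qquad\alpha\in RO(G),
\]
gives a \emph{Chern number} $w[M]\in H_G^\alpha(S^0;\uT)$. Nonequivariantly these numbers determine unitary bordism. Equivariantly, an example of Samperton shows that they cannot.

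\begin{proposition}
There is a finite group $G$ and a closed stably complex $G$-manifold of real dimension two whose Chern numbers all vanish, for every $\alpha$ and $\uT$, but which is not the boundary of a compact stably complex $G$-manifold.
\end{proposition}

\begin{proof}
Samperton \cite{Samperton} found a free, orientation-preserving action of a finite group $G$ on a closed oriented surface $M$ that does not extend to an orientation-preserving action on any compact oriented 3-manifold bounded by $M$. (By \cite{ASSU}, such actions exist whenever the Bogomolov multiplier of $G$ is nonzero.)

The oriented surface $M/G$ is stably parallelizable, so there is an orientation-preserving equivariant trivialization $TM\oplus\R^2\cong M\times\C^2$. Use it as the stably complex structure. A stably complex null-bordism would be oriented, so none exists.

On the other hand, the classifying map of this structure is constant, and remains so after adding trivial summands. Every Chern number is therefore a composite
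\[
 S^2\to S\to\Sigma^{2+\alpha}H\uT.
\]
The second map factors through $H\uA$, because $H\uT$ is an $H\uA$-module. Since $\pi_2^G(H\uA)=0$, the composite is zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASSU}
A.~\'Angel, E.~Samperton, C.~Segovia, and B.~Uribe, \emph{Oriented and unitary equivariant bordism of surfaces}, Algebr. Geom. Topol. \textbf{24} (2024), 1623--1654.

\bibitem{Araki}
S.~Araki, \emph{Equivariant stable homotopy theory and idempotents of Burnside rings}, Publ. Res. Inst. Math. Sci. \textbf{18} (1982), 1193--1212.

\bibitem{ADL}
G.~Z. Arone, W.~G. Dwyer, and K.~Lesh, \emph{Bredon homology of partition complexes}, Doc. Math. \textbf{21} (2016), 1227--1268.

\bibitem{Guide}
A.~Beaudry, C.~Lewis, C.~May, S.~Pauli, and E.~Tatum, \emph{A guide to equivariant parametrized cohomology}, arXiv:2410.13971.

\bibitem{BO1}
A.~Beaudry, C.~Lewis, C.~May, S.~Pauli, and E.~Tatum, \emph{Parametrized $\uF$-cohomology of $B_{C_2}O(1)$}, arXiv:2607.27398.

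\bibitem{BtD}
M.~Bix and T.~tom Dieck, \emph{Characteristic numbers of $G$-manifolds and multiplicative induction}, Trans. Amer. Math. Soc. \textbf{235} (1978), 331--343.

\bibitem{CF}
P.~E. Conner and E.~E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{Co89}
S.~R. Costenoble, \emph{The structure of some equivariant Thom spectra}, Trans. Amer. Math. Soc. \textbf{315} (1989), 231--254.

\bibitem{Co}
S.~R. Costenoble, \emph{The $RO(\Pi B)$-graded $C_2$-equivariant ordinary cohomology of $B_{C_2}U(1)$}, arXiv:1312.0926.

\bibitem{CH}
S.~R. Costenoble and T.~Hudson, \emph{The $C_2$-equivariant ordinary cohomology of $BU(2)$}, arXiv:2411.06411.

\bibitem{CW}
S.~R. Costenoble and S.~Waner, \emph{Equivariant ordinary homology and cohomology}, Lecture Notes in Math., vol. 2178, Springer, 2016.

\bibitem{tD}
T.~tom Dieck, \emph{Characteristic numbers of $G$-manifolds. I}, Invent. Math. \textbf{13} (1971), 213--224.

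\bibitem{Dold}
A.~Dold, \emph{Vollst\"andigkeit der Wuschen Relationen zwischen den Stiefel-Whitneyschen Zahlen differenzierbarer Mannigfaltigkeiten}, Math. Z. \textbf{65} (1956), 200--206.

\bibitem{dS}
P.~F. dos Santos, \emph{A note on the equivariant Dold--Thom theorem}, J. Pure Appl. Algebra \textbf{183} (2003), 299--312.

\bibitem{HK}
J.~Holler and I.~Kriz, \emph{On $RO(G)$-graded equivariant ``ordinary'' cohomology where $G$ is a power of $\Z/2$}, Algebr. Geom. Topol. \textbf{17} (2017), 741--763.

\bibitem{LMS}
L.~G. Lewis, Jr., J.~P. May, and M.~Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math., vol. 1213, Springer, 1986.

\bibitem{MP}
S.~A. Mitchell and S.~B. Priddy, \emph{Stable splittings derived from the Steinberg module}, Topology \textbf{22} (1983), 285--298.

\bibitem{Samperton}
E.~Samperton, \emph{Free actions on surfaces that do not extend to arbitrary actions on 3-manifolds}, C. R. Math. Acad. Sci. Paris \textbf{360} (2022), 161--167.

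\bibitem{Sankar}
K.~Sankar, \emph{Symmetric powers and Eilenberg--Maclane spectra}, arXiv:1904.01708.

\bibitem{Schwede}
S.~Schwede, \emph{Global homotopy theory}, New Math. Monogr., vol.~34, Cambridge Univ. Press, 2018.

\bibitem{Stong}
R.~E. Stong, \emph{Unoriented bordism and actions of finite groups}, Mem. Amer. Math. Soc., no. 103, 1970.

\bibitem{Thom}
R.~Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. \textbf{28} (1954), 17--86.

\bibitem{Wasserman}
A.~G. Wasserman, \emph{Equivariant differential topology}, Topology \textbf{8} (1969), 127--150.

\end{thebibliography}

\end{document}
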